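# The Hawking effect without symmetry: sharp rates for black holes that settle down to Kerr–de Sitter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hawking effect for the Klein–Gordon field on any spacetime whose metric converges exponentially to a subextremal Kerr–de Sitter metric, for every field mass for which classical waves decay. No symmetry is assumed. Every Hadamard state, and its renormalized stress tensor, converges to the thermal (Unruh) one. The exponent is the smaller of the convergence rate of the metric and twice the classical decay rate, and the second bound is sharp. For the massless field, $\langle\phi^2\rangle$ grows linearly in time, and we compute the slope. In Drouot's reflecting-star model we remove the smallness assumption on $\Lambda$ and obtain every exponent below twice the classical decay rate.

## 1. Introduction

### 1.1 Previous results

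Bachelot [Ba] proved the Hawking effect for bosons outside a spherical collapsing star, and Häfner [Hä] for fermions outside a rotating one. Fredenhagen and Haag [FH] traced the effect to the short-distance behaviour of the state at the horizon.

Drouot [Dr] proved convergence at a rate $O(e^{-cT})$ with an unspecified $c>0$. His theorem concerns a massive field, one particular initial state, and a reflecting star in exact Schwarzschild–de Sitter space with small $\Lambda$. He raised the problem of finding a treatment stable under perturbations of the metric. For spherical collapse with $\Lambda=0$, polynomial rates were obtained by Alford [Al].

The expected limit is the Unruh state. It is known to be Hadamard on Schwarzschild [DMP], on Reissner–Nordström–de Sitter [HWZ], and on Kerr–de Sitter under smallness assumptions on the rotation or on $\Lambda$ [K1, K2]. Two Hadamard two-point functions differ by a smooth bisolution, to which classical decay applies [HWZ, HK]. So on those exactly stationary de Sitter backgrounds, attraction to the Unruh state is essentially known. That argument needs a stationary reference state, which a dynamical spacetime does not have.

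For the massless field on Schwarzschild–de Sitter, linear growth of the spherically symmetric part of the Unruh two-point function was found in [NPA] by numerical and approximate methods.

I have not been able to consult the text of the very recent preprint [U], and cannot exclude overlap with it.

### 1.2 Setting

Let $\Lambda,M>0$ and $a\in\mathbb R$ be subextremal, meaning that
$$\mu(r)=(r^2+a^2)(1-\Lambda r^2/3)-2Mr$$
has four distinct real roots. Let $r_-<r_+$ be the two largest, and put $b=1+\Lambda a^2/3$. The surface gravities, angular velocities and areas of the horizons are
$$\kappa_\pm=\frac{|\mu'(r_\pm)|}{2b(r_\pm^2+a^2)},\qquad \Omega_\pm=\frac a{r_\pm^2+a^2},\qquad A_\pm=\frac{4\pi(r_\pm^2+a^2)}b .$$

From Boyer–Lindquist coordinates $(\mathsf t,r,\theta,\varphi_{BL})$ pass to $t=\mathsf t-F(r)$ and $\varphi=\varphi_{BL}-G(r)$, where
$$F'=b(r^2+a^2)\varsigma/\mu,\qquad G'=ba\varsigma/\mu .$$
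Here $\varsigma(r)$ is smooth, $\varsigma(r_\pm)=\pm1$, and $\varsigma$ is chosen so that the level sets of $t$ are spacelike [PV, Remark 1.1]. The function $y_\pm=e^{-2\kappa_\pm F}$ extends to a smooth defining function of $\{r=r_\pm\}$, and $G-\Omega_\pm F$ is smooth near $r_\pm$.

For small $\delta>0$, the Kerr–de Sitter metric $g_0$ is smooth on
$$\mathcal M_0=\mathbb R_t\times X,\qquad X=(r_--\delta,r_++\delta)\times S^2 .$$
On covectors $\tau\,dt+\xi_r\,dr+\eta$, with $\eta\in T^*S^2$, the function $\mathfrak p=(r^2+a^2\cos^2\theta)g_0^{-1}$ equals
$$\mathfrak p=\mu\xi_r^2-2\varsigma\,\mathsf k\,\xi_r-\frac{1-\varsigma^2}{\mu}\mathsf k^2+\mathcal K. \tag{1}$$
Here, with $\Delta_\theta=1+\frac13\Lambda a^2\cos^2\theta$,
$$\mathsf k=b\big((r^2+a^2)\tau+a\eta_\varphi\big),\qquad \mathcal K=\Delta_\theta\eta_\theta^2+\frac{b^2(\eta_\varphi+a\tau\sin^2\theta)^2}{\Delta_\theta\sin^2\theta}.$$
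The exterior region is $\mathcal M_{\rm ext}=\{r_-<r<r_+\}$.

**The spacetime.** Let $g$ be any smooth Lorentzian metric on $\mathcal M=(t_0,\infty)\times X$ such that, for some $\alpha>0$,
$$g-g_0=O(e^{-\alpha t})\quad\text{with all derivatives, uniformly on }X. \tag{G}$$
We take $t_0$ large. Then $\mathcal M$ is globally hyperbolic (§2). One should think of $\mathcal M$ as the late part of a collapse spacetime, about whose earlier history nothing is assumed. By [HV], (G) also holds for the vacuum developments of all small smooth perturbations of slowly rotating Kerr–de Sitter data.

**The field.** Let $P=-\nabla^\mu\nabla_\mu+m^2$, and let $P_0$ be this operator for $g_0$. We assume:

> **(S)** There is $\epsilon>0$ such that every smooth solution of $P_0u=0$ on $[0,\infty)\times X$ satisfies $u=\ell+O(e^{-\epsilon t})$ with all derivatives, locally uniformly on $X$. Here $\ell$ is a constant, and $\ell=0$ if $m>0$.

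By Petersen–Vasy [PV, Theorem 1.6] and Hintz [Hi, Theorem 1.4], **(S) holds in the full subextremal range when $0\le m^2\le\sqrt2\,\Lambda$**. It also holds for each $m\geq0$ when $a$ is zero or small enough [Dy, PV]. Let $\nu$, the classical decay rate, be the supremum of the admissible $\epsilon$.

**States.** Let $\mathcal N^\pm$ be the two halves of the null cone in $T^*\mathcal M\setminus0$, where $\mathcal N^-$ carries the positive-frequency waves $e^{-i\sigma t}$, $\sigma>0$. A state is Hadamard if its two-point function satisfies $\operatorname{WF}(W)\subset\mathcal N^-\times\mathcal N^+$ [Ra]. Such states exist [FNW]. They need not be quasi-free. We define $\langle\phi^2\rangle$ and $\langle T_{\mu\nu}\rangle$ by Hadamard point splitting, with fixed renormalization constants. For a test function $f$, write $f^T(t,x)=f(t-T,x)$.

**Radiation fields.** The map
$$\iota(t,r,\theta,\varphi)=(-t-2F,\,r,\,\theta,\,-\varphi-2G)$$
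is a time-reversing isometry of $(\mathcal M_{\rm ext},g_0)$. For $f\in C_c^\infty(\mathcal M_{\rm ext})$, the advanced solution of $P_0u=f$ is therefore $v\circ\iota$, extended by zero, where $v$ is the retarded solution with source $f\circ\iota$. Put
$$\Psi_\pm(s,\theta,\varphi)=v(s,r_\pm,\theta,\Omega_\pm s-\varphi).$$
These are the traces of $u$ on the past horizons, in corotating coordinates.

### 1.3 Results

**Theorem 1 (massive fields).** Assume (G), (S) and $m>0$. There is exactly one Hadamard state on $(\mathcal M_0,g_0)$ invariant under translations in $t$. It is quasi-free, and for $f\in C_c^\infty(\mathcal M_{\rm ext})$ its two-point function is thermal at the temperatures $\kappa_\pm/2\pi$:
$$W_0(\bar f,f)=\sum_\pm\frac{A_\pm}{2\pi}\big\langle\vartheta_\pm(D_s)\Psi_\pm,\Psi_\pm\big\rangle_{L^2(\mathbb R\times S^2)},\qquad \vartheta_\pm(\sigma)=\frac{\sigma}{1-e^{-2\pi\sigma/\kappa_\pm}} . \tag{2}$$
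Let $0<\gamma\le\alpha$ and $\gamma<2\nu$. Every Hadamard state on $(\mathcal M,g)$ has the following properties.

**(a)** For all $f_1,f_2\in C_c^\infty(\mathcal M_0)$,
$$W(f_1^T,f_2^T)=W_0(f_1,f_2)+O(e^{-\gamma T}).$$
All other $n$-point functions also converge exponentially to those of the invariant state.

**(b)** $\langle\phi^2\rangle$ and $\langle T_{\mu\nu}\rangle$ differ from their values in the invariant state by $O(e^{-\gamma t})$, locally uniformly on $X$, and in particular across both horizons.

The bound $2\nu$ is sharp: for $g=g_0$ and any $\gamma>2\nu$, the estimate in (a) fails for some Hadamard state.

**Theorem 2 (massless fields).** Assume (G) and $m=0$, with any subextremal parameters. Put
$$\boxed{\ \mathfrak D=\frac{\kappa_-A_-+\kappa_+A_+}{\pi\,(A_-+A_+)^2}\ }$$
There is a bisolution $W_0$ on $\mathcal M_0$, depending only on $g_0$, such that for every Hadamard state on $(\mathcal M,g)$ and every $\gamma<\min(\alpha,\nu)$,
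$$W(f_1^T,f_2^T)=(\mathfrak DT+d)\int f_1\,d\mathrm{vol}_{g_0}\int f_2\,d\mathrm{vol}_{g_0}+W_0(f_1,f_2)+O(e^{-\gamma T}).$$
The constant $d$ depends on the state and on $g$. Formula (2) holds whenever $\int f\,d\mathrm{vol}_{g_0}=0$. Both $\langle\phi^2\rangle-\mathfrak Dt$ and $\langle T_{\mu\nu}\rangle$ converge at rate $O(e^{-\gamma t})$, the latter to a state-independent limit.

For $a=0$ and $M\to0$, the slope $\mathfrak D$ tends to the familiar de Sitter value $(\Lambda/3)^{3/2}/4\pi^2$ [VF].

The third theorem concerns the model of [Dr], which has a boundary and is not covered by Theorem 1. Let $a=0$ and let $r_*$ be the tortoise coordinate. The star occupies $r_*\le z_*(\mathsf t)$ for $\mathsf t\ge0$, where $z_*$ is smooth, $-1<z_*'\le0$, and $z_*(\mathsf t)+\mathsf t\to0$. As in [Dr], its surface is smooth and timelike up to and including the event horizon.

Let $H$ be the Dirichlet realization on $L^2((z_*(0),\infty)\times S^2,dr_*d\omega)$ of
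$$D_{r_*}^2+r^{-1}(\partial_{r_*}^2r)+r^{-2}\mu\,(r^{-2}\Delta_\omega+m^2),\qquad \Delta_\omega\ge0 .$$
The initial state has generating functional $e^{-Q/2}$, where
$$Q(u_0,u_1)=\Big\langle H^{1/2}\coth\tfrac{\pi H^{1/2}}{\kappa_+}\,ru_0,ru_0\Big\rangle+\Big\langle H^{-1/2}\coth\tfrac{\pi H^{1/2}}{\kappa_+}\,ru_1,ru_1\Big\rangle .$$
Fix Cauchy data in $C_c^\infty(\mathbb R\times S^2)$. Let $u_T$ solve the Dirichlet problem outside the star with these data at $\mathsf t=T$. Let $u_\pm^*$ be the past radiation fields of the free solution with these data at $\mathsf t=0$.

**Theorem 3 (reflecting star).** For all $m>0$, all $0<\Lambda<1/(9M^2)$ and all $\gamma<2\nu$,
$$Q\big(u_T(0),\partial_{\mathsf t}u_T(0)\big)=2\sum_\pm r_\pm^2\Big\langle D_s\coth\tfrac{\pi D_s}{\kappa_\pm}\,u_\pm^*,u_\pm^*\Big\rangle+O(e^{-\gamma T}).$$

This is the main theorem of [Dr] (Theorem 2 there, equivalently Theorem 3), without the restriction on $\Lambda$ and with an explicit exponent. I do not claim that this particular state saturates the bound $2\nu$.

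**What is new.** Relative to the results described in §1.1, the new points are:

- the Hawking effect, with rates, on non-stationary spacetimes without symmetry;
- a Hadamard extension of the exterior Unruh state (2) across both future horizons, with no smallness of $a$ or $\Lambda$;
- the massless growth law and its exact slope;
- Theorem 3.

**Method.** We subtract from the state a pseudodifferential approximate vacuum, constructed uniformly in time. The remainder is a smooth solution of a forced wave equation in two variables, so classical decay gives its limit and the rate. The limit is identified afterwards, by a scaling argument that needs no rate.

## 2. An approximate vacuum

Embed $\overline X$ in $Y=S^1\times S^2$ and write
$$g=-N^2dt^2+h_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt).$$
Extend the lapse, shift and spatial metric of $g_0$ to $Y$. Extend their differences from those of $g$ by a continuous linear extension operator. After translating $t$, we may assume that $g$ is defined on $(-1,\infty)\times Y$, has spacelike slices, and satisfies (G) there.

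Let $X_{\delta'}=[r_--\delta',r_++\delta']\times S^2$. Beyond the horizons $dr$ is timelike for $g_0$. So we may also assume that, for $\delta/2\le\delta'\le\delta$, future causal curves of $g$ can leave $X_{\delta'}$ but never enter it. Thus $\mathcal M$ is causally convex, hence globally hyperbolic. Forward evolution is well defined on $C^\infty(X)$ and $\mathcal D'(X)$, and backward evolution on $C_c^\infty(X)$.

Fix a density $dx$ on $Y$, equal to $dy_\pm\,d\omega$ near $r=r_\pm$. Adjoints and kernels refer to $dx$, and the volume density of $h$ is written $\sqrt h\,dx$. Put
$$\rho=N/\sqrt h,\qquad \lambda=N|\xi|_h,\qquad \mathbf u=(u,p),\qquad p=\rho^{-1}(\partial_t-\beta)u.$$
Then $\mathcal N^\pm=\{\tau=\beta\cdot\xi\pm\lambda\}$, and $Pu=0$ becomes
$$\partial_t\mathbf u=\mathbf A\mathbf u,\qquad \mathbf A=\begin{pmatrix}\beta&\rho\\-L&-\beta^*\end{pmatrix},\qquad \langle Lu,u\rangle=\int(|du|_h^2+m^2|u|^2)N\sqrt h\,dx .$$
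The principal symbol of $L$ is $\lambda^2/\rho$. Let $U(t,s)$ be the propagator, and let $J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$.

Let $u_f$ be the advanced solution of $Pu=f$. If $Pv=0$ and $t$ precedes $\operatorname{supp}f$, Green's formula gives
$$\int vf\,d\mathrm{vol}_g=-\int\mathbf v(t)\cdot J\mathbf u_f(t)\,dx. \tag{3}$$

A bisolution $W$ has equal-time Cauchy data $C(t)$. This is a $2\times2$ matrix of distributions on $X\times X$, which we also regard as an operator. It satisfies
$$\partial_tC=\mathbf AC+C\mathbf A^*,\qquad W(\bar f_1,f_2)=\langle C(t)J\mathbf u_{f_2}(t),J\mathbf u_{f_1}(t)\rangle \tag{4}$$
for $t$ preceding both supports. Conversely, a solution of the first equation defines a bisolution by the second. For a state, the commutator $W(x,x')-W(x',x)$ has Cauchy data $iJ$.

Let $\Psi_\alpha^k$ consist of the families $B(t)=B_0+\tilde B(t)$ of classical pseudodifferential operators of order $k$ on $Y$ for which every $e^{\alpha t}\partial_t^j\tilde B$ is bounded in $\Psi^k_{\rm cl}$. These classes are stable under products, adjoints and $\partial_t$. They admit asymptotic sums, because Borel's construction can be carried out for countably many bounded families at once. In the next lemma, $\equiv$ means equality modulo $\Psi_\alpha^{-\infty}$. The construction is that of [Ju, GW], made uniform in time.

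**Lemma 4.** There are $z\in\Psi^1_\alpha$ and $q\in\Psi_\alpha^{-1}$, with principal symbols $-i\lambda/\rho$ and $\rho/(2\lambda)$, such that the operators
$$z_1=z,\quad z_2=z^*,\quad Z_j=\binom1{z_j},\quad B_j=\beta+\rho z_j,\quad c_j=Z_jqZ_j^*$$
satisfy
$$\dot Z_j+Z_jB_j\equiv\mathbf AZ_j,\qquad c_1-c_2\equiv iJ,\qquad \dot c_1\equiv\mathbf Ac_1+c_1\mathbf A^*. \tag{5}$$

*Proof.* We solve the Riccati equation
$$\dot z+z\beta+\beta^*z+z\rho z+L\equiv0. \tag{6}$$
Since $\beta+\beta^*$ is a function, $z\beta+\beta^*z$ has order at most that of $z$. So the stated principal symbol leaves an error in $\Psi^1_\alpha$.

Suppose the error lies in $\Psi_\alpha^{1-k}$, $k\geq0$, with principal symbol $e$. Adding to $z$ an element of $\Psi_\alpha^{-k}$ with principal symbol $e/(2i\lambda)$ lowers the order of the error by one. An asymptotic sum solves (6). Taking adjoints shows that $z^*$ also solves (6). This is the first identity in (5).

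Let $q$ be a parametrix of the elliptic operator $\zeta=i(z-z^*)$. Then
$$q(z^*-z)\equiv i,\qquad (z-z^*)q\equiv-i,$$
$$zqz^*-z^*qz=(z-z^*)qz^*+z^*q(z^*-z)\equiv0.$$
This is the second identity.

Subtracting (6) for $z^*$ from (6) for $z$ gives $\dot\zeta+B_1^*\zeta+\zeta B_1\equiv0$. Hence $\dot q\equiv B_1q+qB_1^*$. Together with the first identity, this gives the third. ∎

Write $c=c_1$ and $c_0=\lim_{t\to\infty}c(t)$. The limiting operators satisfy (5) for $g_0$.

Let $V_j(t,s)$ be the propagator of $\partial_t-B_j$ on $Y$. The principal symbols of $B_1$ and $B_2$ are $i(\beta\cdot\xi-\lambda)$ and $i(\beta\cdot\xi+\lambda)$. So $V_1$ and $V_2$ are Fourier integral operators for the null flows in $\mathcal N^-$ and $\mathcal N^+$ respectively. By (5) and Duhamel's formula,
$$U(t,s)Z_j(s)-Z_j(t)V_j(t,s)\ \text{ is smoothing, uniformly for bounded }t-s. \tag{7}$$

Call a bisolution *Hadamard* if it differs by a smooth function from the two-point function of a Hadamard state.

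**Lemma 5.** A bisolution on $\mathcal M$ is Hadamard if and only if $C(s)-c(s)$ is smooth on $X\times X$ for every $s$. The same holds on $\mathcal M_0$ with $c_0$.

*Proof.* Let $W_j$ be the bisolution with data $c_j(s)$ on $Y$ at time $s$. By (7), it is the kernel of $V_j(t,s)q(s)V_j(t',s)^*$ modulo $C^\infty$. Hence
$$\operatorname{WF}(W_1)\subset\mathcal N^-\times\mathcal N^+,\qquad \operatorname{WF}(W_2)\subset\mathcal N^+\times\mathcal N^-.$$

Let $W$ come from a Hadamard state, and put $W'(x,x')=W(x',x)$. Since $c_1-c_2\equiv iJ$, we have $W-W_1=W'-W_2$ modulo $C^\infty$. The two sides have disjoint wave front sets, so both are smooth. Thus $C(s)-c(s)$ is smooth.

The converse follows because a bisolution with smooth data at time $s$ is smooth for $t,t'>s$. ∎

## 3. Smooth solutions on the dynamical spacetime

The decay in (S) loses derivatives, and so does the perturbation $\mathbf A-\mathbf A_0$, where $\mathbf A_0$ is the generator for $g_0$. To combine them we need a growth bound whose exponent does not depend on the number of derivatives.

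**Lemma 6.** There is $C_*$ such that along every null bicharacteristic of $g_0$ over $X$, the spatial covector $\xi=(\xi_r,\eta)$ satisfies $|\xi(t)|\le C_*|\xi(s)|$ for $t\ge s$.

*Proof.* Normalize $|\xi(s)|=1$. By (1), the quantities $\tau$, $\eta_\varphi$ and $\mathcal K$ are conserved. Since $|\eta|^2\le C(\mathcal K+\tau^2)$, the sum $|\tau|+|\eta|$ stays below a fixed constant.

When $|\xi_r|$ is large, $\mathfrak p=0$ forces $\mu=O(|\xi_r|^{-1})$. So $r$ is within $O(|\xi_r|^{-1})$ of $r_-$ or $r_+$, and
$$\frac{d\xi_r}{dt}=-\frac{\partial_r\mathfrak p}{\partial_\tau\mathfrak p}=\frac{\mu'\xi_r^2+O(|\xi_r|)}{2\varsigma b(r^2+a^2)\xi_r+O(1)}=-\kappa_\pm\xi_r+O(1).$$
Thus $|\xi_r|$ decreases whenever it exceeds a fixed threshold. ∎

Fix $\delta'\in[\delta/2,\delta)$, and let $\|\cdot\|_k$ be the norm of $H^k(X_{\delta'})\oplus H^{k-1}(X_{\delta'})$.

**Lemma 7.** There is $\Gamma$, independent of $k\ge1$ and of $\delta'$, such that
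$$\|U(t,s)\mathbf u\|_k\le C_{k,\delta'}e^{\Gamma(t-s)}\|\mathbf u\|_k,\qquad t\ge s\ge0 .$$

*Proof.* Energy estimates on $Y$ give $\Gamma_0\geq0$ such that $U(t,s)$ on $H^1\oplus L^2$, and $V_j(t,s)$ on $L^2$, have norm at most $Ce^{\Gamma_0(t-s)}$. Take $\Gamma=\Gamma_0+1$. The case $k=1$ follows by extending the data to $Y$, since the solution on $X_{\delta'}$ does not depend on the extension.

Let $k\ge2$, and extend $\mathbf u$ to $Y$ by an operator bounded at both levels $k$ and $k-1$. Since $(c_1-c_2)iJ\equiv1$, we have $\mathbf u=Z_1u_1+Z_2u_2$ up to a uniformly smoothing error, where
$$u_1=iqZ_1^*J\mathbf u,\qquad u_2=-iqZ_2^*J\mathbf u .$$
These satisfy $\|u_j\|_{H^l}\le C_k\|\mathbf u\|_l$ for $l=k-1,k$.

Choose $\chi\in C_c^\infty(X;[0,1])$ equal to $1$ near $X_{\delta'}$, and fix $T>0$. Null bicharacteristics of $g_0$ ending over $\operatorname{supp}\chi$ lie over $X$ at all earlier times. By Lemma 6 and continuous dependence on the metric, there is $s_T$ with the following property. For $s\ge s_T$, every null bicharacteristic of $g$ lying over $\operatorname{supp}\chi$ at time $s+T$ satisfies
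$$|\xi(s+T)|\le2C_*|\xi(s)|.$$

Write $V_j=V_j(s+T,s)$. By Egorov's theorem, the operators $V_j^{-1}\langle D\rangle^k\chi V_j$, $s\geq s_T$, form a bounded family in $\Psi^k$. Their principal symbols are bounded by $(2C_*|\xi|)^k$. Gårding's inequality therefore gives
$$\|\chi V_ju_j\|_{H^k}\le C_ke^{\Gamma_0T}\|u_j\|_{H^k}+C_{k,T}\|u_j\|_{H^{k-1}},$$
with $C_k$ **independent of $T$**. Using (7) and commuting $\chi$ through $Z_j$, we get
$$\|U(s+T,s)\mathbf u\|_k\le C_k'e^{\Gamma_0T}\|\mathbf u\|_k+C'_{k,T}\|\mathbf u\|_{k-1},\qquad s\ge s_T .$$

Now fix $T$ so that $C_k'\le e^{T/2}$. By the induction hypothesis at level $k-1$, the numbers $a_n=\|U(s+nT,s)\mathbf u\|_k$ satisfy
$$a_{n+1}\le e^{(\Gamma-1/2)T}a_n+Ce^{\Gamma nT}a_0 .$$
Hence $a_n\le C'e^{\Gamma nT}a_0$. Finite-time energy estimates cover $[0,s_T]$ and intervals shorter than $T$. ∎

From now on, $O(\cdot)$ for smooth functions on $X^n$ refers to every local $C^k$ seminorm. For operators on $C^\infty(X^n)$, it means equicontinuity after division by the stated factor. Such bounds multiply under tensor products, since Hilbert tensor products of local Sobolev norms define the topology of $C^\infty(X^n)$.

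Let $U_0(t)$ be the propagator for $g_0$. By (S) and the Banach–Steinhaus theorem,
$$U_0(t)=\Pi+O(e^{-\epsilon t})\quad\text{for every }\epsilon<\nu . \tag{8}$$
If $m>0$, then $\Pi=0$. If $m=0$, then $\Pi$ projects onto the span of $\mathbf 1=(1,0)$.

Let $\mathbb A$ be the sum of the operators $\mathbf A$ acting in each of $n$ variables. Its propagator is $U^{\otimes n}$.

**Proposition 8.** Let $w$ solve $\partial_tw=\mathbb Aw+R$ on $[0,\infty)\times X^n$. Assume that $w(0)$ and $R$ are smooth and that $R=R_0+O(e^{-\alpha t})$. Put
$$w_0=\int_0^\infty\big(U_0(s)^{\otimes n}-\Pi^{\otimes n}\big)R_0\,ds .$$
Then $w_0+t\,\Pi^{\otimes n}R_0$ solves $\partial_tw=\mathbb A_0w+R_0$ for all $t\in\mathbb R$. Moreover:

- if $m>0$, then $w=w_0+O(e^{-\gamma t})$ whenever $\gamma\le\alpha$ and $\gamma<n\nu$;
- if $m=0$, then $w=w_0+t\,\Pi^{\otimes n}R_0+d\,\mathbf 1^{\otimes n}+O(e^{-\gamma t})$ for a constant $d$ and all $\gamma<\min(\alpha,\nu)$.

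*Proof.* The first assertion follows from $\mathbb A_0w_0=\Pi^{\otimes n}R_0-R_0$ and $\mathbb A_0\Pi^{\otimes n}=0$.

By Duhamel's formula and Lemma 7, $w$ is smooth and $w=O(e^{\theta t})$ for some $\theta>0$. Put $e=(\mathbb A-\mathbb A_0)w+R-R_0$. Then
$$w(t)=U_0(t)^{\otimes n}w(0)+\int_0^tU_0(t-s)^{\otimes n}\big(R_0+e(s)\big)\,ds . \tag{9}$$

The bound on $w$ holds in all seminorms with the same $\theta$, so $e=O(e^{(\theta-\alpha)t})$. Since $U_0=O(1)$, (9) gives $w=O(e^{\theta't})$ for every $\theta'>\max(\theta-\alpha,0)$. After finitely many repetitions, $e=O(e^{-\gamma t})$ for every $\gamma<\alpha$.

Now insert (8) into (9). For $m=0$ this gives the claim, with
$$d\,\mathbf 1^{\otimes n}=\Pi^{\otimes n}\Big(w(0)+\int_0^\infty e(s)\,ds\Big).$$
For $m>0$ we have $U_0^{\otimes n}=O(e^{-n\epsilon t})$. So $w=O(1)$, hence $e=O(e^{-\alpha t})$, and (9) gives the claim. ∎

## 4. Convergence

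We prove Theorems 1 and 2, except for formula (2) and the value of $\mathfrak D$.

**Two-point functions.** Take a Hadamard state and put $w=C-c$ on $X\times X$. By Lemma 5, $w(0)$ is smooth. Since $\mathbf A$ is a real differential operator, (4) and (5) show that $w$ satisfies the hypotheses of Proposition 8 with $n=2$. The source $R$ is the kernel of $\mathbf Ac+c\mathbf A^*-\dot c$.

Define $\mathfrak D$ by $\Pi^{\otimes2}R_0=\mathfrak D\,\mathbf 1\otimes\mathbf 1$, and set $\mathfrak D=d=0$ when $m>0$. Then
$$C_0(t)=c_0+w_0+\mathfrak Dt\,\mathbf 1\otimes\mathbf 1 \tag{10}$$
solves the first equation of (4) for $g_0$ on all of $\mathbb R$. It defines a bisolution $W_0$ on $\mathcal M_0$, which is Hadamard by Lemma 5. Proposition 8 gives
$$C(t)-c(t)=C_0(t)-c_0+d\,\mathbf 1\otimes\mathbf 1+O(e^{-\gamma t})\quad\text{in }C^\infty(X\times X). \tag{11}$$

Let $s$ precede the support of $f$. By (G) and finite-time energy estimates, $\mathbf u_{f^T}(s+T)$ differs by $O(e^{-\alpha T})$ in $C_c^\infty(X)$ from the data at time $s$ of the advanced solution of $P_0u=f$. Also $c(t)-c_0=O(e^{-\alpha t})$ as a distribution. So (4) and (11) give the expansions of $W(f_1^T,f_2^T)$ in both theorems.

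Section 5 shows that $\mathfrak D$ depends only on $g_0$ and $m$. Two bisolutions of the form (10) therefore differ by a smooth stationary bisolution. By (8), this difference is zero if $m>0$ and constant if $m=0$. Absorbing the constant into $d$, we may take $W_0$ independent of $g$ and of all choices.

**The full state, for $m>0$.** Positivity and the commutation relations pass to the limit. So $W_0$ defines an invariant quasi-free Hadamard state.

Sanders [Sa] proved that the truncated $n$-point functions of a Hadamard state are smooth for $n\ne2$. They solve the field equation in each variable, so they decay exponentially by Proposition 8 with $R=0$. This completes (a). Applying (a) with $g=g_0$ to an invariant Hadamard state gives uniqueness.

**Renormalized observables.** Let $\mathcal H$ be the local Hadamard parametrix, truncated at an order for which $W-\mathcal H$ is $C^2$ near the diagonal [Ra]. Let $\mathsf h(t)$ be its equal-time Cauchy data. Up to local curvature terms, the observables are linear combinations of the diagonal values of $W-\mathcal H$ and $\nabla_\mu\nabla_{\nu'}(W-\mathcal H)$.

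We have $C-\mathsf h=w+(c-\mathsf h)$, and (11) controls $w$. It remains to show that the relevant diagonal values of $c-\mathsf h$ and its spatial derivatives converge, at rate $O(e^{-\alpha t})$, to those for $g_0$.

Each is the diagonal value of a continuous difference $k_c-k_{\mathsf h}$, where $k_c$ is the kernel of an element of $\Psi^1_\alpha$. In a chart, put $x'=x+\varepsilon e_1$. As $\varepsilon\downarrow0$, both kernels have expansions
$$\sum_{j=0}^4d_j\varepsilon^{-j}+d'\log\varepsilon+o(1).$$

- For $k_c$, this follows by Fourier transforming the homogeneous symbols of degrees $1,\dots,-3$. The remainder has order $-4$ and a continuous kernel. The coefficient $d_0$ is a continuous linear functional of the operator, locally uniformly in $x$.
- For $k_{\mathsf h}$, it follows by Taylor expansion of the world function and the Hadamard coefficients. Here $d_0$ is a smooth function of a finite jet of $g$ at $(t,x)$.

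The diagonal value is the difference of the two coefficients $d_0$, and each converges at rate $O(e^{-\alpha t})$. This proves (b). It also proves the corresponding claims of Theorem 2, because constants do not contribute to the massless stress tensor.

**Sharpness.** Let $g=g_0$ and $m>0$. Suppose that the estimate in (a) holds for all Hadamard states with some $\gamma>2\nu$. For every real smooth solution $v$, the function $W_0+v\otimes v$ is the two-point function of a Hadamard state. Hence $v(f^T)=O(e^{-\gamma T/2})$ for all $f$.

By Banach–Steinhaus, on each compact set the time translates of $v$ are $O(e^{-\gamma T/2})$ in some negative Sobolev norm. By (S), they are bounded in every Sobolev norm. Interpolation makes them $O(e^{-\epsilon T})$ in every $C^k$, for all $\epsilon<\gamma/2$. This contradicts the definition of $\nu$.

## 5. The limit is thermal

We use the scaling mechanism of [FH, KW] and the time reflection of [Dr]. Throughout this section the metric is $g_0$.

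Fix $f\in C_c^\infty(\mathcal M_{\rm ext})$, with advanced solution $u=v\circ\iota$. The function $v$ vanishes for very negative times. By (S), $v-\ell_f$ decays exponentially with all derivatives, for a constant $\ell_f$ which is zero if $m>0$. At time $t=-T$,
$$u=v\big(s,r,\theta,-\varphi-2G(r)\big),\qquad s=T-2F(r), \tag{12}$$
and this has compact support in $(r_-,r_+)\times S^2$.

Let $\mathcal V_1,\mathcal V_2,\dots$ be finitely many generators of the module of vector fields on $Y$ tangent to the two spheres $r=r_\pm$. The functions $\mathcal V_iF$ and $\mathcal V_iG$ are bounded, and $s\to\infty$ pointwise as $T\to\infty$. By dominated convergence,
$$u\to\ell_f1_{\{r_-<r<r_+\}},\qquad \partial_tu\to0,\qquad \mathcal V_iu\to0\qquad\text{in }L^2(Y). \tag{13}$$
Put $\varepsilon_T=\|u\|^2+\|\partial_tu\|^2+\sum_i\|\mathcal V_iu\|^2$. This is bounded, and it tends to zero if $\ell_f=0$.

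**Step 1: reduction to the horizons.** We have
$$Z_1^*J\mathbf u=p-z^*u=\rho^{-1}\partial_tu-Ku,\qquad K=\rho^{-1}\beta+z^*.$$
The operators $q$, $qK$ and $K^*q$ are bounded on $L^2$, and $w_0$ is smooth. Therefore
$$\langle(c_0+w_0)J\mathbf u,J\mathbf u\rangle=\langle K^*qKu,u\rangle+O(\varepsilon_T).$$
The principal symbol of $K^*qK$ is $(\beta\cdot\xi+\lambda)^2/(2\rho\lambda)$.

Write $y=y_\pm$. At $y=0$ the covector $dy$ is null, and (1) gives $g_0^{-1}(dt,dy)>0$. Thus $\beta y=N|dy|_h$ there, and
$$\rho^{-1}\beta y=\sqrt h\,|dy|_h=\frac{A_\pm}{4\pi}. \tag{14}$$
The last equality holds because the horizon area element is $b^{-1}(r_\pm^2+a^2)\,d\omega$. So on the conormal bundle of $\{y=0\}$, the principal symbol equals $\frac{A_\pm}{4\pi}(|\xi_y|+\xi_y)$.

Let $\chi_\pm=\chi(y_\pm)$, where $\chi$ has small support and equals $1$ near $0$. The principal symbol of
$$K^*qK-\sum_\pm\frac{A_\pm}{4\pi}\chi_\pm\Big((1+D_y^2+\Delta_\omega)^{1/2}+D_y\Big)\chi_\pm$$
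vanishes on both conormal bundles. The symbols of the $\mathcal V_i$ generate the ideal of such functions. So this operator equals $E_0+\sum_iE_i\mathcal V_i$ with all $E_i\in\Psi^0$.

Since also $0\le(1+D_y^2+\Delta_\omega)^{1/2}-|D_y|\le(1+\Delta_\omega)^{1/2}$, we obtain
$$\langle(c_0+w_0)J\mathbf u,J\mathbf u\rangle=\sum_\pm\frac{A_\pm}{2\pi}\big\langle\max(D_y,0)\chi_\pm u,\chi_\pm u\big\rangle+O(\varepsilon_T). \tag{15}$$

**Step 2: the Planck factor.** The operator $\max(D_y,0)$ has kernel $-\frac1{2\pi}(y-y'+i0)^{-2}$. Substitute $y=e^{\kappa(s-T)}$, with $\kappa=\kappa_\pm$. Its quadratic form on $C_c^\infty(0,\infty)$ becomes that of convolution with
$$-\frac{\kappa^2}{8\pi\sinh^2(\kappa(s+i0)/2)} .$$
Let $I(\sigma)$ be the Fourier transform of this kernel. Shifting the contour down by $2\pi/\kappa$ and taking the residue at $0$ gives $(1-e^{-2\pi\sigma/\kappa})I(\sigma)=\sigma$. Hence $I=\vartheta_\pm$.

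By (12), after a $T$-dependent rotation in $\varphi$, which preserves these quadratic forms, $\chi_\pm u$ becomes
$$\Psi_\pm^T(s,\theta,\varphi)=\chi(y)\,v\big(s,r(y),\theta,\Omega_\pm s-\varphi+e(y)\big),\qquad y=e^{\kappa_\pm(s-T)} .$$
Here $e$ is smooth and $e(0)=0$, because $G-\Omega_\pm F$ is smooth. Combining (4) at time $-T$ with (10) and (15) yields
$$W_0(\bar f,f)+\mathfrak DT\Big|\int f\,d\mathrm{vol}\Big|^2=\sum_\pm\frac{A_\pm}{2\pi}\langle\vartheta_\pm(D_s)\Psi_\pm^T,\Psi_\pm^T\rangle+O(\varepsilon_T). \tag{16}$$

**Step 3: the case $m>0$.** Here $\mathfrak D=\ell_f=0$. The functions $\Psi^T_\pm$ and $\partial_s\Psi_\pm^T$ are dominated by $Ce^{-\epsilon|s|}$ and converge pointwise. So $\Psi_\pm^T\to\Psi_\pm$ in $H^1(\mathbb R;L^2(S^2))$. Letting $T\to\infty$ in (16) gives (2). Theorem 1 is proved. ∎

**Step 4: the case $m=0$.** Apply (3) to the constant solution $1$ and integrate by parts:
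$$\int f\,d\mathrm{vol}=-\int p\,dx=-\int\rho^{-1}\partial_tu\,dx-\int u\operatorname{div}(\rho^{-1}\beta)\,dx .$$
Let $T\to\infty$. By (13), (14) and the divergence theorem,
$$\int f\,d\mathrm{vol}=(A_-+A_+)\,\ell_f . \tag{17}$$
If $\int f\,d\mathrm{vol}=0$, then $\ell_f=0$, and the argument of Step 3 gives (2).

Now take $f$ real with $\int f\,d\mathrm{vol}\ne0$. Then
$$\Psi_\pm^T=\ell_f\,\chi(e^{\kappa_\pm(s-T)})1_{s>0}+O(e^{-\epsilon|s|}),$$
so $\|\Psi_\pm^T\|^2=4\pi\ell_f^2T+O(1)$. Differentiating the definition of $\Psi_\pm^T$ gives $\|\partial_s\Psi_\pm^T\|=O(1)$.

Since $\Psi^T_\pm$ is real, only the even part of $\vartheta_\pm$ contributes to (16). This even part is
$$\frac\sigma2\coth\frac{\pi\sigma}{\kappa_\pm}=\frac{\kappa_\pm}{2\pi}+O(\sigma^2).$$
So the right side of (16) equals $\pi^{-1}(\kappa_-A_-+\kappa_+A_+)\ell_f^2\,T+O(1)$. Comparing the coefficients of $T$ and using (17) gives the stated value of $\mathfrak D$. Theorem 2 is proved. ∎

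## 6. The reflecting star

Drouot's state need not be Hadamard, since the star may start moving with nonzero velocity. We show that it has the Hadamard property microlocally along the horizon generators, and that this suffices. Steps 1 and 2 use the Euclidean description of thermal states from [Ja, Gé].

Both sides of Theorem 3 are sums of their values on the real and imaginary parts of the data. So we take the data real.

**Step 1: extending the state across the horizons.** Use Kruskal coordinates $x_1\pm x_0=e^{\kappa_+(\pm\mathsf t-r_*)}$. Then
$$g_0=\mathsf e\,(-dx_0^2+dx_1^2)+r^2d\omega^2,$$
where $\mathsf e$ and $r$ are smooth positive functions of $x_1^2-x_0^2$. With $x_*=e^{-\kappa_+z_*(0)}$, the initial surface is the half $x_1>0$ of
$$\Sigma=\{x_0=0,\ |x_1|<x_*\}\times S^2.$$
On $\Sigma$ we use the density $dx_1d\omega$, so that $p=r^2\partial_{x_0}u$.

Continue the star's surface slightly past the event horizon, and let $\mathcal M=(t_1,\infty)\times X$ with $t_1$ large. The parts of $\mathcal M$ beyond the horizons lie within $O(e^{-\kappa_\pm t_1})$ of them in the transverse Kruskal null coordinates. So $\mathcal M$ misses the star, its past meets only the part of the star's surface just defined, and its past meets $\Sigma$ only in $x_1>-x_*/2$.

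For $f\in L^2_{\rm comp}$ in this past, the advanced Dirichlet solution has data $(u,p)\in H_0^1(\Sigma)\oplus L^2(\Sigma)$ depending continuously on $f$ [Hö, §24.1].

Substituting $x_0=-ix_2$ gives a smooth Riemannian metric on
$$E=\{x_1^2+x_2^2<x_*^2,\ x_2>0\}\times S^2 .$$
Let $\mathfrak V$ be the space of $\Phi\in H^1(E)$ vanishing on the curved boundary, with squared norm
$$\mathcal E(\Phi)=\int_E\big(|\nabla\Phi|^2+m^2|\Phi|^2\big).$$
Let $\mathfrak h\subset\mathfrak V$ be the orthogonal complement of $H^1_0(E)$. It consists of the solutions of the Euclidean field equation.

For $\Phi\in\mathfrak h$, the pair $(\Phi,\,ir^2\partial_{x_2}\Phi)|_\Sigma$ lies in $L^2\oplus H^{-1}$ and depends boundedly on $\Phi$. Let $S\Phi\in L^2_{\rm loc}$ be the Lorentzian Dirichlet solution with these Cauchy data, defined by duality through (3). Set
$$W=\tfrac12SS^*.$$

Let $f$ be real, with data $(u,p)$ on $\Sigma$. Let $\Phi_u\in\mathfrak h$ have trace $u$, and let $\Phi_p\in\mathfrak h$ represent the functional $\Phi\mapsto\int_\Sigma\Phi p$. Green's formula gives $S^*f=-\Phi_p+i\Phi_u$. Hence, for real test functions,
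$$2W(f,f)=\mathcal E(\Phi_u)+\mathcal E(\Phi_p),\qquad 2\operatorname{Im}W(f_1,f_2)=\int_\Sigma\mathbf u_{f_1}\cdot J\mathbf u_{f_2}. \tag{18}$$
The Dirichlet evolution preserves the symplectic form. So on $\mathcal M$, the hermitian bisolutions $W$ and $W_0$ have the same imaginary part. Thus $\widetilde W=W-W_0$ is **real and symmetric**.

Suppose that $f$ is supported in the exterior, so that $(u,p)$ is supported in $x_1>0$. We have
$$\mathcal E(\Phi_u)=\inf_{\Phi|_\Sigma=u}\mathcal E(\Phi),\qquad \mathcal E(\Phi_p)=\sup_{\Phi\neq0}\frac{|\int_\Sigma\Phi p|^2}{\mathcal E(\Phi)} ,$$
with $\Phi$ ranging over $\mathfrak V$. The sphere $x_1=x_2=0$ has codimension two, so in both problems we may restrict to $\Phi$ vanishing near it. In polar coordinates $x_1+ix_2=e^{\kappa_+(i\upsilon-r_*)}$, with $0<\upsilon<l=\pi/\kappa_+$, such $\Phi$ satisfy
$$\mathcal E(\Phi)=\int_0^l\big(\|\partial_\upsilon(r\Phi)\|^2+\|H^{1/2}r\Phi\|^2\big)d\upsilon,\qquad \int_\Sigma\Phi p=\langle r\Phi|_{\upsilon=0},\,r\partial_{\mathsf t}u\rangle .$$
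Here $H$ is nonnegative and injective for every $\Lambda$, because its form on $r\Phi$ is
$$\int\big(r^2|\partial_{r_*}\Phi|^2+r^{-2}\mu|\nabla_\omega\Phi|^2+m^2\mu|\Phi|^2\big)\,dr_*d\omega .$$

The spectral theorem reduces both extremal problems to the scalar energy $\int_0^l(|\psi'|^2+k^2|\psi|^2)$, $k>0$. Its minimum subject to $\psi(0)=1$, $\psi(l)=0$ is $k\coth(lk)$. The maximum of $|\psi(0)|^2$ at unit energy is $k^{-1}\coth(lk)$. With (18), this gives
$$2W(f,f)=Q(u,\partial_{\mathsf t}u). \tag{19}$$

**Step 2: near $\Sigma$, $\operatorname{WF}(S\Phi)\subset\mathcal N^-$.** The construction in Lemma 4 is local. Apply it to the foliation by $x_0$, for which $\beta=0$ and $\rho=r^{-2}$. The Euclidean equation is $\partial_{x_2}\rho^{-1}\partial_{x_2}\Phi=L\Phi$, with coefficients evaluated at $x_0^2=-x_2^2$.

The standard factorization of an elliptic equation at a boundary [LU] says that its solutions satisfy
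$$\rho^{-1}\partial_{x_2}\Phi=-n\Phi\quad\text{on }\Sigma,\ \text{modulo }C^\infty(\Sigma).$$
Here $n(x_2)\in\Psi^1$ is properly supported, has positive principal symbol, and solves
$$\partial_{x_2}n-n\rho n+L=0$$
modulo smoothing operators.

On Taylor series at $\Sigma$, the substitution $x_2=ix_0$, $z=-in$ turns this equation into (6), and it matches the principal symbols. The recursion determines all lower-order symbols uniquely. So $z=-in$ on $\Sigma$ modulo smoothing operators.

The Cauchy data of $S\Phi$ therefore equal $Z_1(\Phi|_\Sigma)$ modulo $C^\infty(\Sigma)$. The claim follows from (7) and finite propagation speed. Note that $\Sigma$ is open, so nothing is asserted at the corner where it meets the star.

**Step 3: propagation along the generators.** Fix $t_2>t_1+2$. Follow backwards the null bicharacteristic through a covector conormal to a horizon, at a time in $[t_2-2,t_2+2]$.

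- On the cosmological horizon, it reaches $\Sigma$ at $x_1=0$ without meeting the star.
- On the event horizon, it meets the star transversally and reflects onto the radial ray $\mathsf t+r_*=0$. Since $\mathsf t+z_*(\mathsf t)<0$, this ray does not meet the star again. It reaches $\Sigma$ at $r_*=0>z_*(0)$.

By continuity, there is an open conic neighbourhood $\mathcal U=-\mathcal U$ of these covectors in which every null covector flows back to $\Sigma$ with at most one reflection, which is transversal.

The wave front set of a Dirichlet solution is invariant along transversally reflected bicharacteristics [Hö, §24.2], and reflection preserves $\mathcal N^\pm$. By Step 2, $\operatorname{WF}(S\Phi)$ misses $\mathcal U\cap\mathcal N^+$ for every $\Phi\in\mathfrak h$.

Let $f\in L^2_{\rm comp}(\mathcal M)$. Then $Wf=\frac12S(S^*f)$, and $\operatorname{WF}(W_0f)\subset\mathcal N^-$ since $W_0$ is Hadamard. So $\operatorname{WF}(\widetilde Wf)$ misses $\mathcal U\cap\mathcal N^+$. Since $\widetilde W$ is real, applying this to $\bar f$ shows that it also misses $\mathcal U\cap\mathcal N^-$. As $\widetilde Wf$ solves the field equation,
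$$\operatorname{WF}(\widetilde Wf)\subset(\mathcal N^+\cup\mathcal N^-)\setminus\mathcal U. \tag{20}$$

**Step 4: averaging in time.** Let $\psi,\psi'\in C_c^\infty(-1,1)$, and let $*$ denote convolution in $t$. The wave front set of $\psi*v$ lies in $\{\tau=0\}$. It also lies in the union of the translates of $\operatorname{WF}(v)$ by times in $\operatorname{supp}\psi$.

By (1) with $a=0$, null covectors with $\tau=0$ satisfy $\mu\xi_r^2+|\eta|^2=0$. There are none over the exterior. If $\delta'>0$ is small enough, all those over $[t_2-2,t_2+2]\times X_{\delta'}$ lie in $\mathcal U$. So by (20), $\psi*\widetilde Wf$ is smooth on
$$O=(t_2-1,t_2+1)\times\operatorname{int}X_{\delta'} .$$
By the closed graph theorem, $f\mapsto\psi*\widetilde Wf$ is continuous from $L^2_{\rm comp}$ to $C^\infty(O)$.

Consequently all derivatives in the first variable of the kernel $(\psi\otimes\psi')*\widetilde W$ lie in $L^2_{\rm loc}(O\times O)$. By symmetry of $\widetilde W$, so do all its derivatives in the second variable. Hence this kernel is smooth on $O\times O$.

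It is also a bisolution. Cutting off its Cauchy data at time $t_2$ outside a neighbourhood of $([r_-,r_+]\times S^2)^2$ does not change it in the future exterior. By (8), it is therefore $O(e^{-\epsilon(t+t')})$ on $\mathcal M_{\rm ext}\times\mathcal M_{\rm ext}$ for $t,t'\geq t_2$ and every $\epsilon<\nu$.

By the Dixmier–Malliavin factorization theorem [DM], every $f\in C_c^\infty(\mathcal M_{\rm ext})$ is a finite sum $\sum_i\psi_i*f_i$ with $\psi_i\in C_c^\infty(-1,1)$ and $f_i\in C_c^\infty(\mathcal M_{\rm ext})$. Thus
$$W(f^T,f^T)=W_0(f,f)+O(e^{-2\epsilon T})\quad\text{for every }\epsilon<\nu. \tag{21}$$

**Conclusion.** Let $u^\circ$ be the free solution with the given data at $\mathsf t=0$. Put $f=P_0(\chi(\mathsf t)u^\circ)$, where $\chi=1$ for $\mathsf t\le1$ and $\chi=0$ for $\mathsf t\ge2$. Then $f\in C_c^\infty(\mathcal M_{\rm ext})$.

For large $T$, the advanced Dirichlet solution with source $f^T$ equals $u_T$ for $\mathsf t\le T$. By (19) and (21), the left side of Theorem 3 equals $2W_0(f,f)+O(e^{-\gamma T})$.

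The fields $\Psi_\pm$ of $f$ are translates of $u_\pm^*$, and they are real. Since $A_\pm=4\pi r_\pm^2$ and the even part of $\vartheta_\pm$ is $\frac\sigma2\coth(\pi\sigma/\kappa_\pm)$, formula (2) identifies $2W_0(f,f)$ with the main term of Theorem 3. ∎

## References

- [Al] F. Alford, *A rigorous study of Hawking radiation on collapsing charged spherically symmetric spacetimes*, preprint (2023).
- [Ba] A. Bachelot, *The Hawking effect*, Ann. Inst. H. Poincaré Phys. Théor. 70 (1999).
- [DM] J. Dixmier, P. Malliavin, *Factorisations de fonctions et de vecteurs indéfiniment différentiables*, Bull. Sci. Math. 102 (1978).
- [DMP] C. Dappiaggi, V. Moretti, N. Pinamonti, *Rigorous construction and Hadamard property of the Unruh state in Schwarzschild spacetime*, arXiv:0907.1034.
- [Dr] A. Drouot, *A quantitative version of Hawking radiation*, arXiv:1510.02398.
- [Dy] S. Dyatlov, *Quasi-normal modes and exponential energy decay for the Kerr–de Sitter black hole*, Comm. Math. Phys. 306 (2011).
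- [FH] K. Fredenhagen, R. Haag, *On the derivation of Hawking radiation associated with the formation of a black hole*, Comm. Math. Phys. 127 (1990).
- [FNW] S. Fulling, F. Narcowich, R. Wald, *Singularity structure of the two-point function in quantum field theory in curved spacetime II*, Ann. Physics 136 (1981).
- [Gé] C. Gérard, *The Hartle–Hawking–Israel state on spacetimes with stationary bifurcate Killing horizons*, Rev. Math. Phys. 33 (2021).
- [GW] C. Gérard, M. Wrochna, *Construction of Hadamard states by pseudo-differential calculus*, Comm. Math. Phys. 325 (2014).
- [Hä] D. Häfner, *Creation of fermions by rotating charged black holes*, Mém. Soc. Math. Fr. 117 (2009).
- [Hi] P. Hintz, *Mode stability for the Klein–Gordon equation on subextremal Kerr–de Sitter spacetimes*, arXiv:2608.25868.
- [HK] P. Hintz, C. Klein, *Universality of the quantum energy flux at the inner horizon of asymptotically de Sitter black holes*, arXiv:2310.19655.
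- [HV] P. Hintz, A. Vasy, *The global non-linear stability of the Kerr–de Sitter family of black holes*, Acta Math. 220 (2018).
- [HWZ] S. Hollands, R. Wald, J. Zahn, *Quantum instability of the Cauchy horizon in Reissner–Nordström–deSitter spacetime*, Class. Quantum Grav. 37 (2020).
- [Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer.
- [Ja] T. Jacobson, *A note on Hartle–Hawking vacua*, Phys. Rev. D 50 (1994).
- [Ju] W. Junker, *Hadamard states, adiabatic vacua and the construction of physical states for scalar quantum fields on curved spacetime*, Rev. Math. Phys. 8 (1996).
- [KW] B. Kay, R. Wald, *Theorems on the uniqueness and thermal properties of stationary, nonsingular, quasifree states on spacetimes with a bifurcate Killing horizon*, Phys. Rep. 207 (1991).
- [K1] C. Klein, *Construction of the Unruh state for a real scalar field on the Kerr–de Sitter spacetime*, arXiv:2206.05073.
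- [K2] C. Klein, *Exploring quantum fields in rotating black holes*, arXiv:2510.17623.
- [LU] J. Lee, G. Uhlmann, *Determining anisotropic real-analytic conductivities by boundary measurements*, Comm. Pure Appl. Math. 42 (1989).
- [NPA] I. Newsome, S. Pla, P. Anderson, *Quantum effects in 3+1 Schwarzschild–de Sitter spacetime: properties of the Hadamard function*, arXiv:2407.21108.
- [PV] O. Petersen, A. Vasy, *Wave equations in the Kerr–de Sitter spacetime: the full subextremal range*, arXiv:2112.01355.
- [Ra] M. Radzikowski, *Micro-local approach to the Hadamard condition in quantum field theory on curved space-time*, Comm. Math. Phys. 179 (1996).
- [Sa] K. Sanders, *Equivalence of the (generalised) Hadamard and microlocal spectrum condition for (generalised) free fields in curved spacetime*, Comm. Math. Phys. 295 (2010).
- [U] *Universality of the Unruh state*, arXiv:2612.17146.
- [VF] A. Vilenkin, L. Ford, *Gravitational effects upon cosmological phase transitions*, Phys. Rev. D 26 (1982).
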